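\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathsf m}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Bianchi--Egnell constant in high dimensions]{The asymptotically sharp constant in the Bianchi--Egnell stability inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the best constant $c_{BE}(n)$ in the Bianchi--Egnell stability inequality in dimension $n$ satisfies $n\,c_{BE}(n)\to4\kappa_3$ as $n\to\infty$. Here $\kappa_N$ is the best stability constant for the Gaussian logarithmic Sobolev inequality on $\R^N$.

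The main step is a dimension reduction: up to an exponential factor, every optimizer for $\kappa_N$ is a function of at most three variables. Hence $\kappa_N=\kappa_3$ for all $N\geq3$, which settles in these dimensions the question whether $\kappa_N$ depends on $N$. We also obtain $\frac12\log2\leq\kappa_N<0.59$ for every $N$.
\end{abstract}

\maketitle

\section{Introduction and main results}

In what follows, $n\geq3$ is the dimension of a sphere and $N\geq1$ that of a Gauss space. Functions are real-valued and are allowed to change sign.

\subsection{The stability of the Sobolev inequality on $\Sph^n$}

Let $\sigma$ be the uniform probability measure on $\Sph^n$ and put
\[ p:=\frac{2n}{n-2},\quad \eps:=p-2=\frac4{n-2},\quad D[u]:=\frac1n\int_{\Sph^n}|\nabla u|^2\,d\sigma,\quad a[u]:=\|u\|_2^2+\eps D[u]. \]
The sharp Sobolev inequality reads $a[u]\geq\|u\|_p^2$. Its optimizers are the multiples of
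\[ h_\zeta(\omega):=\Big(\frac{\sqrt{1-|\zeta|^2}}{1-\zeta\cdot\omega}\Big)^{\frac{n-2}2},\qquad\zeta\in\R^{n+1},\ |\zeta|<1. \]
Answering a question of Brezis and Lieb \cite{BL85}, Bianchi and Egnell \cite{BE} proved that there is $c_{BE}(n)>0$ such that
\begin{equation}\label{BE}
a[u]-\|u\|_p^2\geq c_{BE}(n)\inf_{c\in\R,\,|\zeta|<1}a[u-ch_\zeta]\qquad\text{for all }u\in H^1(\Sph^n).
\end{equation}
We always take $c_{BE}(n)$ to be the best constant. By stereographic projection, it is also the best constant in the Euclidean version of \eqref{BE}.

The proof in \cite{BE} says nothing about the size of $c_{BE}(n)$. K\"onig \cite{K23,K25} showed that \eqref{BE} has a nontrivial optimizer and that
\begin{equation}\label{thresholds}
c_{BE}(n)<\min\Big\{\frac4{n+4},\ 2-2^{\frac{n-2}n}\Big\}.
\end{equation}
The two numbers on the right come from functions close to one bubble and from two separating bubbles. The first explicit lower bound is due to Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}. It has the form $c_{BE}(n)\geq\beta/n$ with a small universal $\beta>0$; see \cite{CLT} for other orders of differentiation. These results identify the order of $c_{BE}(n)$. They leave open whether $n\,c_{BE}(n)$ converges and what its limit is.

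More is known about some relatives of \eqref{BE}. For the reverse Sobolev inequalities of order $2s$ with $s-\frac n2\in(1,2)$, K\"onig \cite{Krev} found that the sharp stability constant is $1$ and is not attained. For the fractional inequality in dimension one, see the conjecture in \cite{K24} and the recent work \cite{PWW}. In both cases the value in question is produced by sequences which converge to a Sobolev optimizer. By \eqref{thresholds}, this mechanism cannot determine $c_{BE}(n)$.

\subsection{The stability of the logarithmic Sobolev inequality}

Let $\gamma$ be the standard Gaussian measure on $\R^N$ and let $\Ent(u^2):=\int u^2\log(u^2/\|u\|_2^2)$. Gross's inequality \cite{Gr} states that
\begin{equation}\label{LSI}
\delta(u):=\int_{\R^N}|\nabla u|^2\,d\gamma-\frac12\Ent(u^2)\geq0\qquad\text{for all }u\in H^1(\gamma).
\end{equation}
By \cite{Ca}, equality holds exactly on the set $\mathcal G$ of multiples of the unit vectors
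\[ g_b(x):=e^{b\cdot x-|b|^2},\qquad b\in\R^N. \]
The corresponding best stability constant is
\begin{equation}\label{kappa}
\kappa_N:=\inf_{u\in H^1(\gamma)\setminus\mathcal G}\ \frac{\delta(u)}{\inf_{g\in\mathcal G}\|u-g\|_2^2}.
\end{equation}
Adding a dummy variable shows that $\kappa_{N+1}\leq\kappa_N$. By letting $n\to\infty$ in \eqref{BE}, it is proved in \cite{DEFFL} that $\inf_N\kappa_N>0$. Dovetta and Serra \cite{DS} have recently shown that \eqref{kappa} is attained. They record as an open question whether $\kappa_N$ depends on $N$.

\subsection{Main results}

Our first result is that the stability problem \eqref{kappa} is at most three-dimensional.

\begin{theorem}\label{thm gauss}
Let $N\geq1$ and let $u$ be an optimizer for \eqref{kappa}. Then there is $k\in\{1,2,3\}$ such that, after a rotation,
\[ u(x',x'')=\tilde u(x')\,g_b(x''),\qquad x'\in\R^k,\quad x''\in\R^{N-k}, \]
for some $b\in\R^{N-k}$ and some optimizer $\tilde u$ for $\kappa_k$. Moreover:
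\begin{enumerate}[(a)]
\item $\kappa_N=\kappa_3$ for all $N\geq3$.
\item $\frac12\log2\leq\kappa_N<0.59$ for all $N\geq1$.
\end{enumerate}
\end{theorem}

The second result identifies the leading term of the Bianchi--Egnell constant.

\begin{theorem}\label{thm limit}
We have
\[ \lim_{n\to\infty}n\,c_{BE}(n)=4\kappa_3. \]
In particular, the limit lies in the interval $[2\log2,\,2.36)$.
\end{theorem}

Let us point out two consequences.
\begin{itemize}
\item The logarithmic Sobolev inequality is stable in every dimension with the constant $\frac12\log2=0.346\ldots$, which is optimal up to a factor $1.71$.
\item After multiplication by $n$, the two bounds in \eqref{thresholds} tend to $4$ and to $4\log2=2.77\ldots$. Thus neither of them is asymptotically sharp.
\end{itemize}
We do not have a closed formula for $\kappa_3$, and we do not decide whether $\kappa_1=\kappa_2=\kappa_3$.

Theorem \ref{thm gauss} is based on the following observation. If $u$ is a normalized optimizer, then $u$ and all of its partial derivatives solve the same linear equation
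\[ (-\Delta+x\cdot\nabla-\log|u|+\kappa_N\Pi)\,v=\kappa_Nv, \]
where $\Pi\geq0$ is an average of rank-one projections. So each variable on which $u$ really depends gives one more eigenvalue of $-\Delta+x\cdot\nabla-\log|u|$ below $0.59$. We then use \eqref{LSI} to show that there are at most four such eigenvalues, whatever $u$ and $N$ are. Eigenfunctions generated by translations have been used for dimension reduction before, in the Gaussian isoperimetric problem \cite{BBJ}, where they are inserted into the second variation.

The upper bound in Theorem \ref{thm limit} is the limiting argument of \cite{DEFFL}. For the lower bound we cut a function on $\Sph^n$ at a well-chosen height. The lower part is a competitor for $\kappa_{n+1}$, and the upper part is ruled out by a two-bubble comparison in the spirit of \cite{K25}. From \cite{DEFFL} we also borrow the use of truncations and of a continuous flow towards the optimizers. The latter idea goes back to Christ \cite{Ch}, and a Yamabe flow was used for this purpose in \cite{CLTW}.

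\subsection{Notation}

Norms, integrals, $\Ent$, $\Var$ and the scalar product $(\cdot,\cdot)$ refer to $\sigma$ or $\gamma$ unless $dx$ is written. We set
\[ \delta_n(u):=\frac{a[u]-\|u\|_p^2}\eps,\qquad\m_n(u):=\max_{|\zeta|<1}(u,h_\zeta^{p-1})^2,\qquad\m(u):=\max_b\,(u,g_b)^2. \]
The maxima exist because $h_\zeta^{p-1}$ and $g_b$ tend weakly to zero as $|\zeta|\to1$ and $|b|\to\infty$. The squared distances in \eqref{BE} and \eqref{kappa} equal $a[u]-\m_n(u)$ and $\|u\|_2^2-\m(u)$. Therefore
\begin{equation}\label{quotients}
\frac{c_{BE}(n)}\eps=\inf\frac{\delta_n(u)}{a[u]-\m_n(u)},\qquad\kappa_N=\inf\frac{\delta(u)}{\|u\|_2^2-\m(u)}.
\end{equation}
The quantities $a$, $\delta_n$, $\m_n$ are invariant under $u\mapsto J_\Phi^{1/p}\,u\circ\Phi$ for conformal maps $\Phi$ with Jacobian $J_\Phi$. This action is transitive on the functions $h_\zeta$.

For $t\in[0,1]$ we let $H(t):=-\frac12\big(t\log t+(1-t)\log(1-t)\big)$. By concavity,
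\begin{equation}\label{H}
H(t)\geq(\log2)\min\{t,1-t\}.
\end{equation}

\section{The Sobolev deficit in high dimensions}

In this section we compare $\delta_n$ with $\delta$. As a first application we prove the following local estimate, which is needed for both theorems. What matters is that its constant is larger than $0.59$.

\begin{proposition}\label{prop local}
There are $n_0$ and $\tau_0>0$ such that the following holds.
\begin{enumerate}[(i)]
\item If $n\geq n_0$, $a[u]=1$ and $\m_n(u)>1-\tau_0$, then $\delta_n(u)\geq\frac23(1-\m_n(u))$.
\item If $N\geq1$, $u\in H^1(\gamma)$, $\|u\|_2=1$ and $\m(u)>1-\tau_0$, then $\delta(u)\geq\frac23(1-\m(u))$.
\end{enumerate}
\end{proposition}

\subsection{Preliminaries}

To a function $f$ on $\Sph^n$ we associate $f^\sharp(x):=f(x/|x|)$ on $(\R^{n+1},\gamma)$. The two functions have the same distribution. Since $\int|x|^{-2}d\gamma=\frac1{n-1}$,
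\begin{equation}\label{lift}
\delta(f^\sharp)=\frac n{n-1}D[f]-\frac12\Ent(f^2).
\end{equation}

\begin{lemma}\label{lem overlap}
Let $f_n,w_n$ be functions on $\Sph^n$, for a sequence $n\to\infty$. Suppose that the $|f_n|^p$ are uniformly integrable, that $\|w_n\|_p$ is bounded and that $\sigma(w_n\neq0)\to0$. Then
\[ \m_n(f_n)=\m(f_n^\sharp)+o(1),\qquad\m_n(f_n+w_n)=\max\{\m_n(f_n),\m_n(w_n)\}+o(1). \]
\end{lemma}

\begin{proof}
Write $\zeta=2b/\sqrt n$. It is enough to understand the scalar products along sequences $b=b_n$ which are either bounded or tend to infinity.

Let $b$ be bounded. For large $n$ we have $h_\zeta^{p-1}\leq\exp(\frac{n+2}2(\zeta\cdot\omega+|\zeta|^2))$. Since $\int e^{\lambda\omega_1}d\sigma\leq e^{\lambda^2/(2n)}$, the functions $h_\zeta^{p-1}$ are bounded in $L^4$. In particular $(w_n,h_\zeta^{p-1})\to0$. A Taylor expansion shows that $\log h_\zeta^{p-1}-(\sqrt n\,b\cdot\omega-|b|^2)\to0$ in probability. Also $|x|/\sqrt n\to1$ in probability. Hence $\|(h_\zeta^{p-1})^\sharp-g_b\|_2\to0$ and $(f_n,h_\zeta^{p-1})=(f_n^\sharp,g_b)+o(1)$.

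Now let $|b|\to\infty$. Put $t=\omega\cdot\zeta/|\zeta|$ and $A=\{t>|\zeta|/2\}$. The measure $h_\zeta^p\sigma$ is the image of $\sigma$ under a conformal map which sends $t$ to $\frac{t+|\zeta|}{1+|\zeta|t}$. By Chebyshev's inequality, $\sigma(A)\leq|b|^{-2}$ and $\int_{A^c}h_\zeta^p\leq\sigma(t\leq-|\zeta|/2)\leq|b|^{-2}$. H\"older's inequality on $A$ and on $A^c$, together with uniform integrability, gives $(f_n,h_\zeta^{p-1})\to0$. Using the half-space $\{b\cdot x>|b|^2\}$ in place of $A$, we also get $(f_n^\sharp,g_b)\to0$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem cylinder}
Let $\varphi\in C_c^\infty(\R^N)$ and $u_n(\omega):=\varphi(\sqrt n\,\omega_1,\dots,\sqrt n\,\omega_N)$. Then
\[ a[u_n]\to\|\varphi\|_2^2,\qquad\delta_n(u_n)\to\delta(\varphi),\qquad\m_n(u_n)\to\m(\varphi). \]
\end{lemma}

\begin{proof}
The law of $\sqrt n(\omega_1,\dots,\omega_N)$ converges to $\gamma$, so $D[u_n]\to\|\nabla\varphi\|_2^2$. Since the $u_n$ are uniformly bounded, $\|u_n\|_p^2=\|u_n\|_2^2+\frac\eps2\Ent(u_n^2)+O(\eps^2)$. This gives the first two limits. The third follows from Lemma \ref{lem overlap} and $\|u_n^\sharp-\varphi\|_2\to0$.
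\end{proof}

\begin{lemma}\label{lem bounded}
For every $K\geq1$ there is $C_K$ such that, if $n\geq10$, $f\in H^1(\Sph^n)$ and $|f|\leq K\|f\|_2$, then
\[ \delta_n(f)\geq D[f]-\tfrac12\Ent(f^2)-C_K\,\eps\Var(f). \]
\end{lemma}

\begin{proof}
We may assume $\|f\|_2=1$, so that $1\leq\|f\|_p^2\leq\int|f|^p$. For $|s|\leq K$, Taylor's formula in $\eps$ gives $|s|^p\leq s^2+\eps s^2\log|s|+\frac12C_K\eps^2(|s|-1)^2$. It remains to note that $\int(|f|-1)^2=2(1-\int|f|)\leq2\Var(f)$.
\end{proof}

\subsection{Splitting at a good height}

The interaction of two pieces of a function is measured by
\[ I_n(x,y):=\eps^{-1}\big(x+y-(x^{p/2}+y^{p/2})^{2/p}\big),\qquad x,y\geq0. \]
This function is nonnegative, concave and homogeneous of degree one, so $I_n(x,y)\geq I_n(1,1)\min\{x,y\}$. Differentiating in $p$, we find that as $n\to\infty$,
\begin{equation}\label{I}
I_n(1,1)\to\log2,\qquad I_n(x_n,y_n)\to H(t)\quad\text{if }(x_n,y_n)\to(t,1-t).
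\end{equation}

\begin{lemma}\label{lem split}
There is a universal constant $C$ with the following property. Let $n\geq10$, $a[u]=1$ and $\delta_n(u)\leq1$. Let $e\leq M_0<M_1$ and set
\[ \tau:=1-\Big(\int u\Big)^2,\qquad\eta:=\frac\tau{\log\log M_1-\log\log M_0}. \]
Then there is $M\in[M_0,M_1]$ such that $f:=\max\{-M,\min\{u,M\}\}$ and $w:=u-f$ satisfy
\begin{equation}\label{split}
\delta_n(u)\geq\delta_n(f)+\delta_n(w)+I_n(\|f\|_p^2,\|w\|_p^2)-C\eta
\end{equation}
and
\begin{equation}\label{split errors}
M^p\sigma(|u|>M)+M\|w\|_1+\big|\|u\|_p^p-\|f\|_p^p-\|w\|_p^p\big|\leq C\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $E(M):=M\int_{\{|u|>M\}}|u|^{p-1}\log|u|$ and $\bar u:=\int u$. We have $\int_e^t\frac{dM}{\log M}\leq\frac{Ct}{\log t}$ and $|\bar u|\leq1$. By Fubini's theorem and the Sobolev inequality,
\[ \int_{M_0}^{M_1}\frac{E(M)\,dM}{M\log M}\leq C\int_{\{|u|>e\}}|u|^p\leq C\|u-\bar u\|_p^p\leq Ca[u-\bar u]^{p/2}\leq C\tau. \]
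So we can choose $M$ with $E(M)\leq C\eta$.

For $z\geq0$, the concavity of $t\mapsto t^\eps$ gives $(M+z)^p-M^p-z^p\leq2(1+\eps)Mz(M+z)^\eps$. Hence
\[ 0\leq X:=\|u\|_p^p-\|f\|_p^p-\|w\|_p^p\leq2(1+\eps)M\int|w||u|^\eps, \]
and \eqref{split errors} follows. Since $\|u\|_p^2=1-\eps\delta_n(u)\geq\frac12$, we have $\|u\|_p^{-\eps}\leq1+\eps$. Therefore
\[ (\|f\|_p^p+\|w\|_p^p)^{2/p}\geq(\|u\|_p^p-X)\|u\|_p^{-\eps}\geq\|u\|_p^2-(1+\eps)X. \]
Moreover $a[u]=a[f]+a[w]+2M\|w\|_1$. These two relations give \eqref{split} with the error term
\[ \frac{2M}\eps\int|w|\big((1+\eps)^2|u|^\eps-1\big). \]
This is at most $8E(M)$, because $(1+\eps)^2t^\eps-1\leq4\eps\,t^\eps\log t$ for $t\geq e$.
\end{proof}

\subsection{The proof of Proposition \ref{prop local}}

Part (ii) follows from part (i), Lemma \ref{lem cylinder} and density. If (i) fails, there are $n\to\infty$ and $u=u_n$ with
\[ a[u]=1,\qquad0<\tau:=1-\m_n(u)\to0,\qquad\delta_n(u)<\tfrac23\tau. \]
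By conformal invariance we may assume that $\int u=\sqrt{\m_n(u)}$. Then $\zeta=0$ is a maximizer in the definition of $\m_n(u)$. Hence $P_1u=0$, where $P_1$ is the projection onto spherical harmonics of degree one.

We apply Lemma \ref{lem split} with $M_0=e$ and a large fixed $M_1$. Below, the constants in $O(\eta)$ are universal. Write $f=\bar f+\rho$ with $\int\rho=0$. Since truncation is a contraction, $\|\rho\|_2^2\leq\tau$. Since $|w|\leq|u-\int u|$, also $\|w\|_2^2\leq\tau$, and thus $\bar f\to1$. By \eqref{split}, both $\delta_n(f)$ and $\delta_n(w)$ are $O(\tau)$.

We have $\Ent(f^2)\leq\int\big(f^2\log(f^2/\bar f^2)-f^2+\bar f^2\big)$, and $s^2\log s^2-s^2+1\leq2(s-1)^2+C|s-1|^3$ for all $s\in\R$. So Lemma \ref{lem bounded} yields
\begin{equation}\label{taylor}
\delta_n(f)\geq D[\rho]-\|\rho\|_2^2-C\|\rho\|_3^3-o(\tau).
\end{equation}
As $|\rho|\leq2M_1$, this shows first of all that $D[\rho]=O(\tau)$. By \eqref{LSI} and \eqref{lift}, $\Ent(\rho^2/\tau)$ is then bounded, so $\rho^2/\tau$ is uniformly integrable. Since $\rho$ is bounded and tends to zero in probability, we conclude that $\|\rho\|_3^3=o(\tau)$.

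Linear functions $\ell$ on $\Sph^n$ satisfy $\|\ell\|_4\leq3^{1/4}\|\ell\|_2$. Consequently
\[ \|P_1\rho\|_2=\|P_1w\|_2\leq3^{1/4}\sigma(|u|>e)^{1/4}\|w\|_2=o(\sqrt\tau). \]
The eigenvalues of $D$ on spherical harmonics of degree at least two exceed $2$. Thus \eqref{taylor} gives $\delta_n(f)\geq\|\rho\|_2^2-o(\tau)$.

Finally, $a[f]=\bar f^2+\|\rho\|_2^2+o(\tau)$ and $a[w]=\|w\|_p^2+o(\tau)$. By \eqref{split errors},
\[ \tau=a[f]+a[w]+2M\|w\|_1-\Big(\int u\Big)^2=\|\rho\|_2^2+\|w\|_p^2+O(\eta)+o(\tau). \]
In particular $\|w\|_p\leq\|f\|_p$ for large $n$. Now \eqref{split} and \eqref{I} imply
\[ \tfrac23\tau>\|\rho\|_2^2+(\log2)\|w\|_p^2-O(\eta)-o(\tau)\geq(\log2)\tau-O(\eta)-o(\tau). \]
Since $\log2>\frac23$ and $\eta=\tau/\log\log M_1$, this is impossible if $M_1$ is large enough. \qed

\section{Dimension reduction in Gauss space}

Theorem \ref{thm gauss} follows from three propositions and from the bound $\kappa_N\leq\kappa_1<0.59$, which is checked in Lemma \ref{lem test}. The first proposition is essentially due to Dovetta and Serra \cite{DS}. We include a proof in order to have the equation in the form we need. Let $L:=\Delta-x\cdot\nabla$ and let $G(x):=(2\pi)^{-N/4}e^{-|x|^2/4}$, so that $d\gamma=G^2dx$.

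\begin{proposition}\label{prop EL}
The infimum $\kappa_N$ is attained. Let $u$ be an optimizer with $\|u\|_2=1$. Then $uG$ is of class $C^2$ and decays exponentially together with its first and second derivatives. There is a probability measure $\theta$ on the compact set $\mathcal B:=\{b:(u,g_b)^2=\m(u)\}$ such that
\begin{equation}\label{EL}
-Lu-u\log|u|=\kappa_Nu-F,\qquad F:=\kappa_N\int_{\mathcal B}(u,g_b)\,g_b\,d\theta(b).
\end{equation}
\end{proposition}

\begin{proposition}\label{prop derivative}
Let $u$ be as in Proposition \ref{prop EL}, and let $v=cu+\xi\cdot\nabla u$ with $c\in\R$ and $\xi\in\R^N$. Then $v\in H^1(\gamma)$, $v^2\log|u|\in L^1(\gamma)$ and
\[ \int\big(|\nabla v|^2-v^2\log|u|\big)\,d\gamma\leq\kappa_N\|v\|_2^2. \]
\end{proposition}

\begin{proposition}\label{prop count}
Let $u\in L^2(\gamma)$ with $\|u\|_2=1$ and let $\lambda\in\R$. Let $\mathcal V\subset H^1(\gamma)$ be a subspace such that every $v\in\mathcal V$ satisfies $v^2\log|u|\in L^1(\gamma)$ and
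\[ \int\big(|\nabla v|^2-v^2\log|u|\big)\,d\gamma\leq\lambda\|v\|_2^2. \]
\begin{enumerate}[(i)]
\item If $\dim\mathcal V\geq2$, then $\lambda\geq\frac12\log2$.
\item If $\dim\mathcal V\geq5$, then $\lambda\geq0.592$.
\end{enumerate}
\end{proposition}

Here $v^2\log|u|$ is understood to be zero where $v=0$.

\begin{proof}[Proof of Theorem \ref{thm gauss}]
Let $u$ be a normalized optimizer. Let $\mathcal V$ be the range of the linear map $(c,\xi)\mapsto cu+\xi\cdot\nabla u$ and write $\dim\mathcal V=k+1$. Since $\kappa_N<0.59$, Propositions \ref{prop derivative} and \ref{prop count}(ii) show that $k\leq3$.

The kernel of this map has dimension $N-k$ and contains no vector $(c,0)$ with $c\neq0$. Hence there are a subspace $Y\subset\R^N$ of dimension $N-k$ and a vector $b\in Y$ such that $\xi\cdot\nabla u=(b\cdot\xi)u$ for all $\xi\in Y$. This means that $u=\tilde u(x')g_b(x'')$ with $x'\in Y^\perp$ and $x''\in Y$. Since $u\notin\mathcal G$, we have $k\geq1$, and Proposition \ref{prop count}(i) gives $\kappa_N\geq\frac12\log2$.

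The functions $u$ and $\tilde u$ have the same norm and the same values of $\delta$ and $\m$. Thus $\kappa_k\leq\kappa_N$. By monotonicity, $\kappa_k=\kappa_{k+1}=\dots=\kappa_N$ and $\tilde u$ is an optimizer for $\kappa_k$. As optimizers exist for every $N$, (a) and (b) follow.
\end{proof}

\subsection{The proof of Proposition \ref{prop EL}}

\textit{Step 1: Existence.} In terms of $f=uG$ we have, with $c_N=\frac N2+\frac N4\log2\pi$,
\[ \delta(u)=\int\Big(|\nabla f|^2-\frac12f^2\log\frac{f^2}{\int f^2dx}-c_Nf^2\Big)dx,\qquad(u,g_b)=\int f(x)\,G(x-2b)\,dx. \]
In this step we regard $\delta$ and $\m$ as translation invariant functionals of $f$. They make sense on $W:=\{f\in H^1(\R^N):f^2\log f^2\in L^1(dx)\}$, which contains $G\,H^1(\gamma)$. By cutting off and mollifying, the infimum over $W$ is still $\kappa_N$.

Let $f_j=u_jG$ be a minimizing sequence with $\int f_j^2dx=1$ and $\m(f_j)\to m$. Proposition \ref{prop local}(ii) shows that $m<1$. Fix $q>2$ close to $2$. By the inequalities of Jensen and Gagliardo--Nirenberg,
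\[ \int f_j^2\log f_j^2\,dx\leq\frac2{q-2}\log\int|f_j|^qdx\leq C+\frac N2\log\int|\nabla f_j|^2dx. \]
Since $\delta(f_j)$ is bounded, it follows that $f_j$ is bounded in $H^1$, that $f_j^2\log f_j^2$ is bounded in $L^1$, and that $\int|f_j|^qdx$ is bounded away from zero. By Lions' vanishing lemma \cite{Li}, after translating and passing to a subsequence, $f_j\to f\neq0$ weakly in $H^1$ and almost everywhere.

Let $r_j=f_j-f$ and $t=\int f^2dx\in(0,1]$. Under the bounds just obtained, the Brezis--Lieb lemma holds for the function $s^2\log s^2$ \cite{BL83,Ar}. That is, $f\in W$ and $\int(f_j^2\log f_j^2-r_j^2\log r_j^2)\,dx\to\int f^2\log f^2dx$. Consequently
\begin{equation}\label{BL}
\delta(f_j)=\delta(f)+\delta(r_j)+H(t)+o(1).
\end{equation}
Weak convergence gives $\m(f)\leq m$. It also gives $\m(r_j)\leq m+o(1)$, because $r_j$ can only overlap with translates of $G$ which escape to infinity. Since $\m(f)\leq t$ and $\m(r_j)\leq1-t+o(1)$, we get $\m(f)+\m(r_j)\leq m+\min\{t,1-t\}+o(1)$. Thus \eqref{BL} and \eqref{H} imply
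\[ \kappa_N(1-m)\geq\kappa_N(1-m)+(\log2-\kappa_N)\min\{t,1-t\}. \]
Hence $t=1$ and $\m(f)=m<1$. By \eqref{BL}, $f$ is an optimizer in $W$.

\textit{Step 2: The equation.} Let $f=uG$ be any normalized optimizer in $W$. It minimizes $\delta(u)+\kappa_N\m(u)-\kappa_N\|u\|_2^2$. The set $\mathcal B$ is compact because $\m(u)>0$ and $(u,g_b)\to0$ as $|b|\to\infty$. Taking the one-sided derivative in a direction $\varphi\in C_c^\infty$, we obtain
\[ \int\big(\nabla u\cdot\nabla\varphi-u\varphi\log|u|-\kappa_Nu\varphi\big)\,d\gamma+\kappa_N\max_{b\in\mathcal B}\,(u,g_b)(\varphi,g_b)\geq0. \]
As $\theta$ varies, the functions $F$ in \eqref{EL} form a convex and weak-$*$ compact set of distributions. The last inequality says that no test function separates this set from $Lu+u\log|u|+\kappa_Nu$. So \eqref{EL} follows from the Hahn--Banach theorem.

\textit{Step 3: Decay.} Equation \eqref{EL} is equivalent to
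\[ -\Delta f=f\log|f|+(c_N+\kappa_N)f-FG, \]
where $FG$ is smooth and has Gaussian decay together with its derivatives. The nonlinearity is subcritical, so local elliptic estimates show that $f$ is continuous and tends to zero at infinity. By Kato's inequality, $-\Delta|f|+4|f|\leq|FG|$ outside a large ball. The maximum principle gives $|f|\leq Ce^{-|x|}$. Since $s\log|s|$ is locally H\"older continuous, $W^{2,q}$ and Schauder estimates on unit balls show that $f\in C^2$ and that $\nabla f$ and $\nabla^2f$ decay exponentially. In particular $u\in H^1(\gamma)$. \qed

\subsection{The proof of Proposition \ref{prop derivative}}

Every $b\in\mathcal B$ is a critical point of $b\mapsto(u,g_b)$, so $(u,xg_b)=2b\,(u,g_b)$. Gaussian integration by parts gives $(\nabla u,g_b)=(u,(x-b)g_b)=b\,(u,g_b)$. Hence $(v,g_b)=(c+\xi\cdot b)(u,g_b)$ on $\mathcal B$. Since $\nabla g_b=b\,g_b$, we obtain the key identity
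\begin{equation}\label{key}
cF+\xi\cdot\nabla F=\kappa_N\int_{\mathcal B}(v,g_b)\,g_b\,d\theta(b).
\end{equation}

We want to apply $c+\xi\cdot\nabla$ to \eqref{EL}. Because $u$ may vanish, we use difference quotients. Let $u_t(x):=e^{ct}u(x+t\xi)$ and define $F_t$ in the same way. Then
\[ -Lu_t+t(cu_t+\xi\cdot\nabla u_t)-u_t\log|u_t|=\kappa_Nu_t-F_t. \]
Let $v_t:=(u_t-u)/t$. By Proposition \ref{prop EL}, $(|v_t|+|\nabla v_t|)G$ decays exponentially, uniformly for small $t$. So $v_t\to v$ in $H^1(\gamma)$. We subtract \eqref{EL} from the equation for $u_t$ and test with $v_t/t$. This gives
\begin{equation}\label{quotient}
\int q_tv_t^2=\int|\nabla v_t|^2+(cu_t+\xi\cdot\nabla u_t,v_t)-\kappa_N\|v_t\|_2^2+\Big(\frac{F_t-F}t,v_t\Big),
\end{equation}
where $q_t(x)$ is the mean of $1+\log|s|$ over the interval between $u(x)$ and $u_t(x)$. By \eqref{key}, the right side of \eqref{quotient} converges to
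\[ \int|\nabla v|^2+(1-\kappa_N)\|v\|_2^2+\kappa_N\int_{\mathcal B}(v,g_b)^2\,d\theta(b). \]
On the left side, $q_t\leq C(1+|x|^2)$ and $q_t\to1+\log|u|\in[-\infty,\infty)$ pointwise. Also $v=0$ almost everywhere on $\{u=0\}$. By Fatou's lemma, the limit is at most $\int(1+\log|u|)v^2$. In particular this integral is finite. Dropping the nonnegative integral over $\mathcal B$ proves the claim. \qed

\subsection{The proof of Proposition \ref{prop count}}

(i) We argue as in the Krahn--Szeg\H o inequality. The function $v\mapsto\|v_+\|_2^2-\|v_-\|_2^2$ is odd and continuous, so there is $v\in\mathcal V$ with $\|v_\pm\|_2^2=\frac12$. Let $\mu_\pm:=\int_{\{v_\pm>0\}}u^2$. By \eqref{LSI} and Jensen's inequality,
\[ \lambda\geq\sum_\pm\frac12\int v_\pm^2\log\frac{2v_\pm^2}{u^2}\geq-\frac14\log(\mu_+\mu_-)\geq\frac12\log2, \]
because $\mu_++\mu_-\leq1$.

(ii) We replace the two pieces $v_\pm$ by a family of pieces indexed by $\Sph^3$. Choose orthonormal $v_1,\dots,v_4\in\mathcal V$ which are orthogonal to $|u|$, and put
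\[ V:=\tfrac12(v_1,\dots,v_4),\qquad R:=|V|,\qquad\Theta:=V/R\in\Sph^3\quad\text{where }R>0. \]
Let $\nu$ be the law of $\Theta$ under the probability measure $R^2d\gamma$, and let $z$ be its barycenter. Then $\int\Theta\otimes\Theta\,d\nu=\frac14\mathrm{Id}$ and $z_i=\frac12(R,v_i)$. By the inequalities of Jensen and Bessel,
\begin{equation}\label{radial}
\int R^2\log\frac{R^2}{u^2}\geq-\log\,(R,|u|)^2\geq1-(R,|u|)^2\geq4|z|^2.
\end{equation}

Let $d\alpha$ be the uniform probability measure on $\Sph^3$. Let $K_j(t)$ be the multiple of $(1+t)^j$ for which $\int K_j(\alpha\cdot\Theta)\,d\alpha=1$. For $\alpha\in\Sph^3$ we define
\[ w_\alpha:=R\sqrt{K_8(\alpha\cdot\Theta)},\qquad q(\alpha):=\|w_\alpha\|_2^2=\int K_8(\alpha\cdot\Theta)\,d\nu(\Theta). \]
Each $w_\alpha$ is a Lipschitz function of $V$ and so belongs to $H^1(\gamma)$. When we average $|\nabla w_\alpha|^2$ over $\alpha$, the mixed term vanishes by the normalization of $K_8$. By rotation invariance, each of the three tangent directions of $\Sph^3$ contributes one third of the integral in Lemma \ref{lem kernels}(i). Therefore
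\[ \int|\nabla w_\alpha|^2\,d\alpha=|\nabla R|^2+\frac{16}{17}R^2|\nabla\Theta|^2\leq|\nabla V|^2. \]
We apply \eqref{LSI} to every $w_\alpha$ and integrate in $\alpha$. Together with the hypothesis, this gives
\begin{equation}\label{chain}
2\lambda\geq\int\big(2|\nabla V|^2-R^2\log u^2\big)\geq\int R^2\log\frac{R^2}{u^2}+\iint K_8\log\frac{K_8}{q(\alpha)}\,d\alpha\,d\nu.
\end{equation}
Here and below, $K_j$ stands for $K_j(\alpha\cdot\Theta)$. To bound the last term, write $\log\frac{K_8}q=\log K_6-\log\frac{K_6q}{K_8}$. Jensen's inequality for the probability measure $K_8\,d\alpha\,d\nu$ and Lemma \ref{lem kernels}(ii), (iii) give
\begin{align*}
\iint K_8\log\frac{K_8}q\,d\alpha\,d\nu&\geq\iint K_8\log K_6\,d\alpha\,d\nu-\log\iint K_6\,q\,d\alpha\,d\nu\\
&\geq1.332-\log(1.159+2|z|^2)\geq1.184-2|z|^2.
\end{align*}
In the last step we used $\log1.159<0.148$. Inserting this and \eqref{radial} into \eqref{chain}, we get $2\lambda\geq1.184$. \qed

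\section{The limit of the Bianchi--Egnell constant}

We now prove Theorem \ref{thm limit}. By Theorem \ref{thm gauss}, $\kappa:=\kappa_3=\min_N\kappa_N$. Let
\[ \kappa':=\liminf_{n\to\infty}\frac{c_{BE}(n)}\eps. \]
The following lower bound holds for all sequences which do not spread out over an unbounded number of bubbles.

\begin{lemma}\label{lem global}
For a sequence $n\to\infty$, let $u_n\in H^1(\Sph^n)$ satisfy
\[ a[u_n]=1,\qquad\delta_n(u_n)\to d<1,\qquad\m_n(u_n)\to m,\qquad\m_n(|u_n|)\to\mu>0. \]
Then there is $t\in[\mu,1]$ such that
\begin{equation}\label{global}
d\geq\kappa\,(t-m)_++\kappa'(1-t-m)_++H(t).
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $n$ from functions and pass to subsequences freely. After a conformal transformation, $(\int|u|)^2=\m_n(|u|)$. Note that $\|u\|_p\to1$.

By a diagonal argument, $t_k:=\lim_n\int_{\{|u|\leq k\}}|u|^p$ exists for every integer $k$. If $M_1=M_1(n)$ tends to infinity slowly enough, then $\int_{\{|u|\leq M_1\}}|u|^p\to\sup_kt_k$. The functions $|u|^p\mathbf 1_{\{|u|\leq M_1\}}$ are then uniformly integrable. Slowing $M_1$ down further, we ensure that $\eps M_1\to0$ and $\eps C_K\to0$ for $K=2M_1/\sqrt\mu$, with $C_K$ from Lemma \ref{lem bounded}.

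We apply Lemma \ref{lem split} with $M_0=\log M_1$, so that $\eta\to0$ and $M\to\infty$. By \eqref{split errors}, the functions $|f|^p$ are uniformly integrable, $\sigma(w\neq0)\to0$, and
\[ \|f\|_p^2\to t,\qquad\|w\|_p^2\to1-t,\qquad\|f\|_1^2\to\mu \]
for some $t\in[\mu,1]$. Since $M^\eps\to1$, also $\|f\|_2^2\to t$. Lemma \ref{lem overlap} shows that $\m(f^\sharp)$ and $\m_n(w)$ are at most $m+o(1)$.

For the upper part, \eqref{BE} and $a[w]\geq\|w\|_p^2$ give
\[ \delta_n(w)\geq\kappa'(1-t-m)_+-o(1). \]
For the lower part, Lemma \ref{lem bounded} gives $\delta_n(f)\geq D[f]-\frac12\Ent(f^2)-o(1)$. Here $\delta_n(f)$ is bounded by \eqref{split}, and $\Ent(f^2)=O(\log M)$. So $D[f]=o(n)$. By \eqref{lift} and $\kappa_{n+1}=\kappa$,
\[ \delta_n(f)\geq\delta(f^\sharp)-o(1)\geq\kappa\,(t-m)_+-o(1). \]
Now \eqref{global} follows from \eqref{split} and \eqref{I}.
\end{proof}

The remaining sequences will be reduced to this case by a flow.

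\begin{lemma}\label{lem flow}
Let $u$ be smooth and positive on $\Sph^n$, with $a[u]=1$ and $\m_n(u)<m_0<1$. Then there is a positive $\tilde u$ with $a[\tilde u]=1$, $\m_n(\tilde u)=m_0$ and $\delta_n(\tilde u)\leq\delta_n(u)$.
\end{lemma}

\begin{proof}
By Ye's theorem \cite{Ye}, the normalized Yamabe flow starting from any smooth metric in the round conformal class exists for all times. It converges smoothly to a metric of constant scalar curvature, which is round by \cite{Ob}. In terms of conformal factors, this is a smooth path of positive functions $u_t$ from $u$ to a multiple of some $h_\zeta$. Along it, $\|u_t\|_p$ is constant and $a[u_t]$ is nonincreasing. Hence $\delta_n(u_t)/a[u_t]$ is nonincreasing, while $\m_n(u_t)/a[u_t]$ is continuous and tends to $1$. We take $\tilde u=u_t/\sqrt{a[u_t]}$ for a suitable $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm limit}]
Lemma \ref{lem cylinder} with $N=3$, together with \eqref{quotients} and density, gives $\limsup c_{BE}(n)/\eps\leq\kappa$. Since $n\eps\to4$, it remains to exclude that $\kappa'<\kappa$.

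Assume that $\kappa'<\kappa$. Along a sequence $n\to\infty$, choose $u_n$ with
\[ a[u_n]=1,\qquad\frac{\delta_n(u_n)}{1-\m_n(u_n)}\to\kappa',\qquad\m_n(u_n)\to m,\qquad\m_n(|u_n|)\to\mu. \]
Clearly $m\leq\mu$. Since $\kappa'<\frac23$, Proposition \ref{prop local} shows that $m<1$.

\textit{Case 1: $\mu>0$.} We apply Lemma \ref{lem global} with $d=\kappa'(1-m)$. We have $(t-m)_++(1-t-m)_+\geq1-m-\min\{t,1-t\}$. So \eqref{global} and \eqref{H} give
\[ 0\geq(\kappa-\kappa')(t-m)_++(\log2-\kappa')\min\{t,1-t\}. \]
Both coefficients are positive and $t>0$. Hence $t=1$ and then $m=1$, a contradiction.

\textit{Case 2: $\mu=0$.} Then $m=0$ and $\delta_n(|u_n|)=\delta_n(u_n)\to\kappa'$. Since $H(s)/s\to\infty$ as $s\to0$, we can fix $m_0\in(0,1)$ so small that
\begin{equation}\label{m0}
\min\{H(m_0),(\kappa-\kappa')(1-m_0)\}>2\kappa'm_0.
\end{equation}
We approximate $|u_n|$ in $H^1$ by smooth positive functions and apply Lemma \ref{lem flow}. This produces positive $\tilde u_n$ with $a[\tilde u_n]=1$, $\m_n(\tilde u_n)=m_0$ and $\limsup\delta_n(\tilde u_n)\leq\kappa'$. Lemma \ref{lem global} applies to a subsequence, with $m=\mu=m_0$. It yields $t\in[m_0,1]$ such that
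\[ 2\kappa'm_0\geq(\kappa-\kappa')(t-m_0)+H(t). \]
The right side is concave in $t$, so its minimum over $[m_0,1]$ is attained at an endpoint. This contradicts \eqref{m0} and finishes the proof.
\end{proof}

\appendix

\section{Some computations}

The following test function is a Gaussian analogue of the two-bubble functions studied in \cite{K24}.

\begin{lemma}\label{lem test}
We have $\kappa_1<0.59$.
\end{lemma}

\begin{proof}
Let $u(x)=\cosh x$. Then $Z:=\|u\|_2^2=\frac12(1+e^2)$ and $\|u'\|_2^2=Z-1$. Since $(u,g_b)=e^{(1-b^2)/2}\cosh b$, we have $\m(u)=e$.

Put $y=e^{-2|x|}$, so that $u^2=\frac{(1+y)^2}{4y}$ and $\log u=|x|-\log2+\log(1+y)$. From its cubic term on, the series $(1+y)^2\log(1+y)=y+\frac32y^2+\frac13y^3-\frac1{12}y^4+\dots$ is alternating with decreasing terms. So its sum is at least $y+\frac32y^2+\frac14y^3$, and
\[ u^2\log u\geq(|x|-\log2)\,u^2+\tfrac14+\tfrac38y+\tfrac1{16}y^2. \]
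We have
\[ \mu_1:=\int y\,d\gamma=e^2\operatorname{erfc}(\sqrt2)=0.33620\ldots,\qquad\mu_2:=\int y^2d\gamma=e^8\operatorname{erfc}(\sqrt8)=0.18882\ldots \]
and $\int|x|u^2d\gamma=\sqrt{2/\pi}+e^2-\mu_1$. Hence
\[ \int u^2\log u\,d\gamma\geq\sqrt{2/\pi}+e^2-Z\log2+\tfrac14-\tfrac58\mu_1+\tfrac1{16}\mu_2>5.3311. \]
Since $Z-1+\frac12Z\log Z<6.2016$, we get $\delta(u)<0.8705$. Finally $Z-e>1.4762$, so $\kappa_1<0.8705/1.4762<0.59$.
\end{proof}

Recall that $K_j(t)$ is the multiple of $(1+t)^j$ which is a probability density on $(\Sph^3,d\alpha)$ when $t=\alpha\cdot\Theta$.

\begin{lemma}\label{lem kernels}
For $\Theta\in\Sph^3$ the following holds.
\begin{enumerate}[(i)]
\item $\int\big|\nabla_\alpha\sqrt{K_8(\alpha\cdot\Theta)}\big|^2d\alpha=\frac{48}{17}$.
\item $\int K_8(\alpha\cdot\Theta)\log K_6(\alpha\cdot\Theta)\,d\alpha>1.332$.
\item If $\nu$ is a probability measure on $\Sph^3$ with barycenter $z$ and $\int\Theta\otimes\Theta\,d\nu=\frac14\mathrm{Id}$, then
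\[ \iiint K_6(\alpha\cdot\Theta)K_8(\alpha\cdot\Theta')\,d\alpha\,d\nu(\Theta)\,d\nu(\Theta')\leq1.159+2|z|^2. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Under $K_8\,d\alpha$, the variable $y=\frac{1+t}2$ has the beta distribution with parameters $\frac{19}2$ and $\frac32$. The integral in (i) is the mean of $16\frac{1-y}y$, which is $16\cdot\frac{3/2}{17/2}$.

We have $K_6=\frac{4096}{429}y^6$. The mean of $\log y$ is $\psi(\frac{19}2)-\psi(11)$, where $\psi=\Gamma'/\Gamma$. So the integral in (ii) equals
\[ 12\sum_{i=1}^9\frac1{2i-1}-6\sum_{i=1}^{10}\frac1i-\log429=1.3322\ldots. \]

For (iii) we use the polynomial method for spherical designs \cite{DGS}. Let $U_\ell(\cos\vartheta)=\sin((\ell+1)\vartheta)/\sin\vartheta$. Expanding $\cos^{2j}(\vartheta/2)\sin\vartheta$ by the binomial theorem gives
\[ K_j=\sum_{\ell=0}^j(\ell+1)\,c_{j,\ell}\,U_\ell,\qquad c_{j,\ell}=\frac{j!\,(j+2)!}{(j-\ell)!\,(j+\ell+2)!}. \]
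By the Funk--Hecke formula, the integral over $\alpha$ in (iii) is $\sum_{\ell=0}^6k_\ell U_\ell(t)$, where now $t=\Theta\cdot\Theta'$ and $k_\ell=(\ell+1)c_{6,\ell}c_{8,\ell}$. Explicitly,
\[ (k_0,\dots,k_6)=\Big(1,\ \frac{32}{33},\ \frac{14}{33},\ \frac{448}{4719},\ \frac{50}{4719},\ \frac{32}{61347},\ \frac1{122694}\Big). \]
Under $\nu\otimes\nu$, the mean of $U_1=2t$ is $2|z|^2$ and the mean of $U_2=4t^2-1$ is zero. The polynomial $S(t):=(t+\frac14)^2(t-1)$ is nonpositive on $[-1,1]$, and
\[ U_3=8S+U_2-\tfrac14U_1+\tfrac32,\qquad U_4=(16t+8)S-\tfrac14U_2+\tfrac94U_1+\tfrac54. \]
Since $k_3>k_4$, the total coefficient of $S$ in $k_3U_3+k_4U_4$ is positive on $[-1,1]$, and this term can be dropped. For $\ell=5,6$ we use $|U_\ell|\leq\ell+1$. Thus the integral in (iii) is at most
\[ 1+\tfrac32k_3+\tfrac54k_4+6k_5+7k_6+2\big(k_1-\tfrac14k_3+\tfrac94k_4\big)|z|^2. \]
The constant term is $1.1588\ldots$ and the bracket is smaller than $1$.
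\end{proof}

\end{document}
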